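\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{quest}[theorem]{Question}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Center bundles of Anosov diffeomorphisms:\\ one foliation or none}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a one-dimensional center bundle of an Anosov diffeomorphism of an infranilmanifold is always uniquely integrable, and that the conjugacy with the algebraic model straightens the center foliation. On a torus, a center bundle of any dimension either is tangent to exactly one foliation, which is straightened in the same way, or has no integral manifold at all. No closeness to the algebraic model is assumed. We also show that the second case occurs: we construct a volume preserving Anosov diffeomorphism of $\T^{20}$ whose center bundle has no integral manifold, even after $C^1$ perturbation.
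\end{abstract}

\section{Introduction}

The unstable bundle of an Anosov diffeomorphism is seldom Lipschitz, but the dynamics makes it uniquely integrable. A curve tangent to it shrinks under backward iteration, and so cannot leave an unstable manifold. A similar argument applies to the fast part of the unstable bundle, when there is one. It says nothing about the slow part, and H\"older continuity does not help. A H\"older line field may be tangent to no foliation, and Bonatti and Franks \cite{BF} showed that it may be tangent to a continuum of them.

We show here that the second phenomenon never occurs for Anosov diffeomorphisms of tori, and that the first can occur only if the slow bundle has dimension greater than one.

A $C^1$ diffeomorphism $f$ of a closed manifold $M$ is \emph{partially hyperbolic} if there is a dominated splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ into non-zero invariant bundles, with $E^{ss}$ uniformly contracted and $E^{uu}$ uniformly expanded. It is \emph{absolutely} partially hyperbolic if the rates on the three bundles are separated by constants. An \emph{integral manifold} of a bundle is a connected $C^1$ immersed manifold whose tangent spaces are fibers of the bundle. We call $f$ \emph{dynamically coherent} if $E^{ss}\oplus E^c$ and $E^c\oplus E^{uu}$ are tangent to invariant foliations.

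By the theorem of Franks and Manning \cite{Fr,Ma}, an Anosov diffeomorphism of an infranilmanifold is topologically conjugate to a hyperbolic affine automorphism. On a torus this is its linear part. Every known Anosov diffeomorphism has such an algebraic model.

\begin{theorem}\label{t.line}
Let $f$ be a partially hyperbolic Anosov diffeomorphism with $\dim E^c=1$, topologically conjugate to a hyperbolic affine automorphism $L$ of an infranilmanifold. Then $E^c$ is uniquely integrable and $f$ is dynamically coherent. Moreover $L$ is partially hyperbolic, with bundles of the same dimensions, and the conjugacy sends the center foliation of $f$ to that of $L$.
\end{theorem}

On tori we can treat center bundles of every dimension.

\begin{theorem}\label{t.torus}
Let $f$ be a partially hyperbolic Anosov diffeomorphism of $\T^d$ with linear part $L$. Suppose that $E^c$ has at least one integral manifold, however small. Then $L$ is partially hyperbolic, with bundles of the same dimensions, $f$ is dynamically coherent, and $E^c$ is tangent to exactly one foliation. The conjugacy sends this foliation to the linear center foliation of $L$. In particular it is invariant.
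\end{theorem}

The existence of an integral manifold is a real hypothesis.

\begin{theorem}\label{t.example}
There is a $C^\infty$ volume preserving Anosov diffeomorphism $f$ of $\T^{20}$ which is absolutely partially hyperbolic, with bundles of dimensions $10$, $9$ and $1$, although the ten unstable eigenvalues of its linear part have the same modulus. For $f$, and for every diffeomorphism $C^1$ close to $f$, the center bundle has no integral manifold.
\end{theorem}

These results are motivated by the questions in \cite{BF}. Bonatti and Franks asked whether a one-dimensional center bundle is uniquely integrable, whether it is tangent to a foliation, and whether such a foliation can be found invariant. They were concerned above all with robustly transitive and stably ergodic systems, and they expected integrability to fail for larger center bundles. Without further hypotheses a one-dimensional center need not be tangent to any foliation \cite{RHU}, and there are robustly transitive, stably ergodic examples which are not dynamically coherent \cite{BGHP}. The relations among the different notions of integrability are discussed in \cite{BW}.

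Anosov diffeomorphisms are the oldest robustly transitive and stably ergodic systems, and the integrability of their intermediate bundles was already studied in \cite{JPL}. Positive results have been available in the following situations:
\begin{itemize}
\item near the algebraic model \cite{HPS,Go};
\item along paths of partially hyperbolic diffeomorphisms starting at the model \cite{FPS,PS};
\item for absolutely partially hyperbolic systems whose strong foliations are quasi-isometric \cite{Br,Ha};
\item on $\T^3$ \cite{BBI,Po,HP}.
\end{itemize}
See \cite{Hu} for a recent list of the known cases on tori. Theorems~\ref{t.line} and~\ref{t.torus} need none of these assumptions. In the other direction, Wilkinson \cite{Wi} observed that certain automorphisms of nilmanifolds have non-integrable center, because of a non-zero Lie bracket. Theorem~\ref{t.example} shows that integrability can fail for an Anosov diffeomorphism of a torus, where no bracket is available. It also shows that a dominated splitting need not be inherited by the linear part.

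Our proofs of the first two theorems turn stable holonomies into translations by means of the conjugacy, a device familiar from smooth rigidity \cite{Go}. The new points are that every translate of a complete integral manifold is again one, and that certain shears then preserve integral manifolds as well. The construction for the third theorem uses the twist of Nash \cite{Na} and an oscillation of the kind used in convex integration \cite{Gr}.

Our arguments use the algebraic model, and say nothing about diffeomorphisms which are not Anosov. Within the Anosov class we do not know the answer to the following.

\begin{quest}
Can a two-dimensional center bundle of an Anosov diffeomorphism of a torus fail to be integrable? Does Theorem~\ref{t.torus} hold on nilmanifolds?
\end{quest}

\section{The proof of Theorem~\ref{t.line}}\label{s.line}

We begin with a discussion in which the center may have any dimension. Let $TM=E^s\oplus E^u$ be the Anosov splitting. Any two dominated splittings are nested, so $E^u=E\oplus E^{uu}$, where $E=E^c\cap E^u$. We assume that $k=\dim E\ge1$.

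Our conclusions are not affected by passing to an iterate or to a finite cover. We may therefore suppose that $L$ is an automorphism of a nilmanifold $N/\Gamma$. We identify $M$ with $N/\Gamma$ by the conjugacy and lift everything to $N$. Thus $f$ and $L$ are the same map, and $N$ has two smooth structures. Unless we say otherwise, the words smooth, tangent and length refer to the structure coming from $M$.

Let $N^s$ and $N^u$ be the stable and unstable subgroups of $L$, and let $V$ be the Lie algebra of $N^u$. We also write $L$ for the induced linear map of $V$, and we put $|w|=|\log w|$ for $w\in N^u$. After taking an iterate, $|Lw|\ge2|w|$. The unstable manifold of $x$ is $N^ux$, and each integral manifold of $E$ lies in a single unstable manifold.

The \emph{chord} from $x$ to a nearby point $x'$ is the vector of $T_xN$ which the Riemannian exponential map sends to $x'$. For $w\in N^u$ close to $1$, $w\ne1$, decompose the chord from $x$ to $wx$ as $\xi^s+\xi+\xi^{uu}$ according to $E^s\oplus E\oplus E^{uu}$. Its \emph{slope} is
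\[
\sigma(x,w)=|\xi^{uu}|/|\xi|\in[0,\infty].
\]
The two points lie in one local unstable manifold, so $\xi^s$ is negligible in comparison with the chord as $w\to1$, uniformly in $x$. The function $\sigma$ is continuous, and it is $\Gamma$-periodic in $x$. Hence it is uniformly continuous as long as $|w|$ stays in a compact interval not containing $0$.

After taking another iterate, $Df^{-1}$ divides the ratio $|\xi^{uu}|/|\xi|$ by at least $2$. Since $f$ is $C^1$, it follows that
\[
\sigma(L^{-1}x,L^{-1}w)\le\tfrac12\sigma(x,w)+o(1)
\]
as $w\to1$, provided $\sigma(x,w)\le1$. So for every small $\delta>0$ there are numbers $c_n\le1$, tending to $0$, such that for all $n\ge0$
\begin{equation}\label{e.back}
0<|w|\le2\delta\ \text{ and }\ \sigma(x,w)\le1
\quad\Longrightarrow\quad \sigma(L^{-n}x,L^{-n}w)\le c_n .
\end{equation}
Let $n(w)$ be the largest integer $n$ with $|L^nw|\le\delta$. Then $|L^{n(w)}w|>\delta/\|L\|$, and $n(w)\to\infty$ as $w\to1$.

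\begin{rem}\label{r.chords}
Suppose that a subset of $N$ is a topological $k$-manifold, and that the angles which its chords make with $E$ tend to zero with their lengths. Then it is a $C^1$ submanifold tangent to $E$. Indeed, near any of its points it projects injectively to the fiber of $E$. By invariance of domain it is a graph over an open set, and the hypothesis says that this graph is differentiable with tangent spaces $E$. The same reasoning applies to any continuous bundle.

In particular, let $\Sigma\subset N^u$ be closed, connected and a topological $k$-manifold, and let $x\in N$. By (\ref{e.back}), the set $\Sigma x$ is a complete integral manifold of $E$ provided that
\begin{equation}\label{e.test}
\sigma\bigl(L^{n(w)}(yx),\,L^{n(w)}w\bigr)\le1
\end{equation}
for all distinct $y,z\in\Sigma$ such that $w=zy^{-1}$ is close enough to $1$.
\end{rem}

We call a closed set $\Sigma\subset N^u$ a \emph{sheet} if $\Sigma x$ is an embedded integral manifold of $E$ for \emph{every} $x\in N$. The images of a sheet under $L^{\pm1}$ and under right translations of $N^u$ are sheets.

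\begin{prop}\label{p.sheets}
If $\delta$ is small enough, the following hold.
\begin{enumerate}
\item Every complete integral manifold of $E$ in $N$ has the form $\Sigma x$, where $\Sigma$ is a sheet.
\item If $y,z$ are distinct points of a sheet and $w=zy^{-1}$ satisfies $|w|\le2\delta$, then $\sigma(x,w)\le1/2$ for every $x\in N$.
\end{enumerate}
\end{prop}

We first deduce Theorem~\ref{t.line} from this proposition.

\begin{proof}[Proof of Theorem~\ref{t.line}]
Replacing $f$ by $f^{-1}$ if necessary, we have $E=E^c$ and $k=1$. We may assume that $E$ has an orientation which $f$ preserves. Call a chord of slope at most $1$ \emph{positive} if its component in $E$ is positive. For small $\delta$, the backward iteration in (\ref{e.back}) takes positive chords to positive chords.

Let $W\subset V$ consist of $0$ and of the vectors $v$ such that $\exp(\R v)$ is a sheet and the chords from $x$ to $\exp(tv)x$ are positive for all $x$ and all small $t>0$. Then $W$ is a cone, $LW=W$, and $W\cap(-W)=\{0\}$. We claim the following.
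\begin{itemize}
\item[$(*)$] Suppose that $w_j\to1$, that the chords from $x$ to $w_jx$ are all positive, and that $\sup_x\sigma(x,w_j)\to0$. Then every limit $u$ of the vectors $\log w_j/|w_j|$ belongs to $W$.
\end{itemize}
To see this, fix $x$ and a small $t>0$. The points $w_j^{\,i}x$, for $0\le i\le t/|w_j|$, lie in a small normal chart centered at $x$, and the last of them tends to $\exp(tu)x$. For large $j$, their successive differences in this chart lie in a closed convex cone around the positive half of $E(x)$. The aperture of this cone tends to $0$ with $t$, uniformly in $x$. Adding the differences, we see that the chord from $x$ to $\exp(tu)x$ lies in the same cone. Remark~\ref{r.chords} now gives $u\in W$.

Suppose that $w_j=z_jy_j^{-1}\to1$, where $y_j$ and $z_j$ are distinct points of a sheet. By Proposition~\ref{p.sheets} and (\ref{e.back}), statement $(*)$ applies after replacing some of the $w_j$ by their inverses. Sheets exist, by Peano's theorem and Proposition~\ref{p.sheets}. Hence $W\ne\{0\}$. Applying $(*)$ to $\exp(v_j/j)$, where the $v_j$ are unit vectors of $W$, we see that $W$ is closed.

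If $v\in W$ and $|v|=\delta$, the chords from $x$ to $\exp(v)x$ are positive and have slope at most $1/2$. By compactness there is $\varepsilon\in(0,\delta)$ such that, for $|v'-v|\le\varepsilon$, the chords from $x$ to $\exp(v')x$ are positive and have slope at most $1$. By (\ref{e.back}), statement $(*)$ applies to the sequence $L^{-n}\exp(v')$. Therefore every limit $T$ of the linear maps $L^{-n}/\|L^{-n}\|$ of $V$ satisfies
\begin{equation}\label{e.open}
Tv'\in W\quad\text{whenever }v\in W,\ |v|=\delta\text{ and }|v'-v|\le\varepsilon .
\end{equation}
It follows that $Tv\ne0$, since otherwise $W$ would contain two opposite non-zero vectors. By compactness again, there is $c>0$ such that $|L^{-n}v|\ge c\|L^{-n}\|\,|v|$ for all $v\in W$ and $n\ge0$. Applying this to $L^nv$, we get
\[
\|L^{-n}\|\,|L^nv|\le|v|/c .
\]

Let $\lambda$ be the least modulus of an eigenvalue of $L$ on $V$, and let $V_\lambda$ be the sum of the generalized eigenspaces of that modulus. We have $\|L^{-n}\|\ge\lambda^{-n}$, and for each fixed $v\ne0$ the numbers $\lambda^{-n}|L^nv|$ are bounded away from zero. So the last inequality shows that $\lambda^n\|L^{-n}\|$ is bounded, and that $\lambda^{-n}|L^nv|$ is bounded for $v\in W$. The first fact means that $L$ is semisimple on $V_\lambda$, and the second implies that $W\subset V_\lambda$.

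Along a suitable subsequence, $\lambda^nL^{-n}$ therefore converges to the spectral projection onto $V_\lambda$. By (\ref{e.open}), the set $W\setminus\{0\}$ is open in $V_\lambda\setminus\{0\}$. It is also closed there, non-empty, and disjoint from its negative. Hence $V_\lambda$ is a line and $W$ is a half-line.

Now let $\Sigma$ be any sheet. By $(*)$, the directions of the vectors $\log(zy^{-1})$, for $y,z\in\Sigma$, tend to $V_\lambda$ as $zy^{-1}\to1$. We apply Remark~\ref{r.chords} in the Lie group structure of $N^u$. It shows that $\Sigma$ is tangent to the right invariant line field defined by $V_\lambda$, so that $\Sigma$ is a coset of $\exp(V_\lambda)$. Every integral arc of $E$ extends to a complete integral curve. Thus $E$ is uniquely integrable, and its integral curves are the cosets $\exp(V_\lambda)x$.

Finally, a bracket of $V_\lambda$ with a stable vector involves only eigenvalues of modulus less than $\lambda$, and so is stable. Hence $N^s\exp(V_\lambda)$ is a subgroup. Up to a negligible error, a short chord of one of its cosets is the sum of a short center chord and a short stable chord. By Remark~\ref{r.chords} these cosets are tangent to $E^s\oplus E^c$. Since $E^c\oplus E^{uu}=E^u$, the diffeomorphism $f$ is dynamically coherent.
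\end{proof}

The proof of Proposition~\ref{p.sheets} rests on an estimate which is the same for all complete integral manifolds. Here $k$ is again arbitrary.

\begin{lem}\label{l.uniform}
If $\delta$ is small enough, every complete integral manifold $P$ of $E$ in $N$ is embedded and closed. If $x$ and $wx$ belong to $P$ and $0<|w|\le2\delta$, then $\sigma(x,w)\le1/2$.
\end{lem}

\begin{proof}
Since $E$ is uniformly continuous, a complete integral manifold contains, around each of its points, a graph of small slope over a disc of uniform size. So there is $r>0$ with the following property. Two points of a complete integral manifold at intrinsic distance $\rho\in(0,r]$ are joined by a chord of length at least $\rho/2$ and of slope at most $1/2$. Let $\Lambda=\sup\|Df\|$. Choose $\delta$ so small that the chord from $x$ to $wx$ has length at most $r/(2\Lambda)$ whenever $|w|\le2\delta$.

Take two distinct points of the abstract manifold $P$, with images $x$ and $wx$, and suppose that $|w|\le2\delta$. Let $\rho_n$ be their intrinsic distance in $f^n(P)$. As $f^{-1}$ contracts $E$, we have $\rho_n\le r$ for very negative $n$. If $n<0$ and $\rho_n\le r$, then $|L^nw|\le2\delta$ gives $\rho_n/2\le r/(2\Lambda)$, and hence $\rho_{n+1}\le r$. By induction $\rho_0\le r$.

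So the chord from $x$ to $wx$ has slope at most $1/2$ and length at least $\rho_0/2$. The length estimate, together with completeness, shows that $P$ is embedded and closed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.sheets}]
Item 2 follows from Lemma~\ref{l.uniform} and the definition of a sheet.

For item 1, let $\Sigma\subset N^u$ be closed, connected and a topological $k$-manifold. Let $X(\Sigma)$ be the set of $x\in N$ for which $\Sigma x$ is an integral manifold. We must show that $X(\Sigma)$ is either empty or all of $N$. It is invariant under right multiplication by $\Gamma$. It is also closed: by Lemma~\ref{l.uniform}, applied to the iterates of $\Sigma x$, each $x\in X(\Sigma)$ satisfies (\ref{e.test}) for all distinct $y,z\in\Sigma$, and this condition passes to limits.

Let $\{1\}=Z_0\subset Z_1\subset\dots\subset N$ be the ascending central series. We prove by induction on $j$ that $Z_jX(\Sigma)=X(\Sigma)$ for every $\Sigma$. Assume this for $j-1$. Since $Z_{j-1}$ is normal and $L$-invariant, Lemma~\ref{l.uniform} gives
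\begin{equation}\label{e.central}
\sigma\bigl(g\,L^n(yx),\,L^nw\bigr)\le1/2\qquad\text{for all }g\in Z_{j-1},
\end{equation}
whenever $x\in X(\Sigma)$, $y$ and $z$ are distinct points of $\Sigma$, $w=zy^{-1}$ and $n=n(w)$.

Let $s\in Z_j\cap N^s$. We can write $ys=sgy$ with $g\in Z_{j-1}$, so that
\[
L^n(ysx)=L^n(s)\,L^n(g)\,L^n(yx).
\]
As $w\to1$ we have $n\to\infty$ and $L^n(s)\to1$. By (\ref{e.central}) and the uniform continuity of $\sigma$, the point $sx$ satisfies (\ref{e.test}) for all small $w$. Hence $sx\in X(\Sigma)$.

Thus $X(\Sigma)$ is invariant under the normal subgroup $H=Z_{j-1}(Z_j\cap N^s)$. The group $Z_j/Z_{j-1}(\Gamma\cap Z_j)$ is a torus on which $L$ induces a hyperbolic automorphism. The image of $H$ is the stable subgroup of this automorphism, and is therefore dense. So for $x\in X(\Sigma)$, the subset $xH(\Gamma\cap Z_j)$ of $X(\Sigma)$ is dense in $xZ_j=Z_jx$. Since $X(\Sigma)$ is closed, the induction is complete.
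\end{proof}

\section{The proof of Theorem~\ref{t.torus}}

We keep the notation of Section~\ref{s.line}. Now $N=\R^d$ and $N^u=V$, and we write the group law additively.

\begin{prop}\label{p.linear}
Suppose that $E$ has an integral manifold. Then $V$ has an $L$-invariant subspace $V^c$ of dimension $k$ whose eigenvalues are strictly smaller in modulus than those of $V/V^c$. The sheets are exactly the translates of $V^c$.
\end{prop}

Again we begin by deducing the theorem.

\begin{proof}[Proof of Theorem~\ref{t.torus}]
We have $E^c=E'\oplus E$, where $E'=E^c\cap E^s$. Let $P$ be an integral manifold of $E^c$ in $\R^d$, and let $y\in P$. Consider the set $Q$ of points, in a small neighborhood of $y$ in $P$, which lie in the unstable manifold of $y$. The short chords of $Q$ are nearly tangent to both $E^c$ and $E^u$, hence to $E$. So $Q$ projects injectively to $E(y)$, with Lipschitz inverse. By Peano's theorem in $P$, every short segment of $E(y)$ starting at the origin lifts to a curve in $P$ tangent to $E$, and such a curve stays in $Q$. Hence the projection covers a neighborhood of the origin, and near $y$ the set $Q$ is an integral manifold of $E$.

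Proposition~\ref{p.linear} now provides a subspace $V^c_+$ for $E$. In the same way, using $f^{-1}$, we obtain a subspace $V^c_-$ for $E'$. (If one of the two bundles is zero, so is the corresponding subspace.) This gives the partially hyperbolic splitting of $L$.

A short chord of a translate of $V^c_-\oplus V^c_+$ is the sum of two chords, nearly tangent to $E'$ and to $E$. By Remark~\ref{r.chords}, these translates form a foliation tangent to $E^c$. The same argument gives invariant foliations tangent to $E^s\oplus E$ and to $E'\oplus E^u$. So $f$ is dynamically coherent.

Finally, let $P$ be a leaf of the lift of any foliation tangent to $E^c$. It is complete. The components of its intersections with unstable manifolds are complete integral manifolds of $E$, and so are translates of $V^c_+$. Likewise $P$ is a union of translates of $V^c_-$. By following these two families for a short distance from a point $y$, we see that a small neighborhood of $y$ in $P$ contains a neighborhood of $y$ in $y+V^c_-+V^c_+$. The two manifolds have the same dimension, so they agree near $y$. This proves uniqueness.
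\end{proof}

To prove Proposition~\ref{p.linear}, let $D\subset V$ be the closure of the union of the sets $\Sigma-\Sigma$, taken over all sheets $\Sigma$. It is $L$-invariant. By Proposition~\ref{p.sheets},
\begin{equation}\label{e.D}
\sigma(x,w)\le1/2\quad\text{for all }x,\text{ if }w\in D\text{ and }0<|w|<2\delta .
\end{equation}

\begin{lem}\label{l.D}
There is $\varepsilon>0$ such that the following hold.
\begin{enumerate}
\item Let $\Sigma\subset V$ be closed, connected and a topological $k$-manifold. If $\dist(L^{n(w)}w,D)\le\varepsilon$ for all small non-zero $w\in\Sigma-\Sigma$, then $\Sigma$ is a sheet.
\item If $\Sigma$ is a sheet and $z\in V$ satisfies $z-\Sigma\subset D$, then $z\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $\varepsilon$, the hypothesis of item 1 implies (\ref{e.test}) for every $x$, by (\ref{e.D}) and the uniform continuity of $\sigma$.

For item 2, choose $y\in\Sigma$. After applying a high power of $L^{-1}$ we may assume that $z$ is as close to $y$ as we wish. Near $y$ the integral manifold $\Sigma$ contains a graph over a disc of uniform size in $E(y)$. So some $y'\in\Sigma$, close to $y$, has the same projection to $E(y)$ as $z$. If $y'\ne z$, the chord from $y'$ to $z$ has large slope. This contradicts (\ref{e.D}).
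\end{proof}

The main step is the next lemma. It says that a sheet which varies in a fast direction must contain lines in the slower directions.

\begin{lem}\label{l.shear}
Let $V_1\subset V_2$ be $L$-invariant subspaces of $V$, and let $\Sigma\subset V_2$ be a sheet with $\Sigma+V_1=\Sigma$. Let $e\in V_2$, and let $\ell$ be a linear form on $V_2$ which vanishes on $V_1$ and on $e$. Assume that
\[
C=\sup_{n\ge0}\ \dist(L^ne,V_1)\,\|\ell\circ L^{-n}\|<\infty .
\]
If $\ell|_\Sigma$ is not locally constant at $y\in\Sigma$, then $y+\R e\subset\Sigma$.
\end{lem}

\begin{proof}
The maps $T_t(v)=v+t\ell(v)e$ form a one-parameter group of linear maps of $V_2$. We first show that $T_t\Sigma$ is a sheet.

Let $w\in\Sigma-\Sigma$ be small and non-zero, and put $w'=T_tw$ and $n=n(w')$. Write $L^ne=e_n+v_n$, where $v_n\in V_1$ and $|e_n|=\dist(L^ne,V_1)$. Then
\[
L^nw'=\bigl(L^nw+t\ell(w)v_n\bigr)+t\ell(w)e_n .
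\]
The term in parentheses lies in $L^n(\Sigma-\Sigma)\subset D$. Since $\ell(w)=\ell(w')$, the last term has norm at most $|t|\,C\,|L^nw'|\le|t|\,C\delta$. By Lemma~\ref{l.D}, the set $T_t\Sigma$ is a sheet when $|t|\,C\delta\le\varepsilon$. It lies in $V_2$ and is invariant under translation by $V_1$, so the argument can be repeated. Hence $T_t\Sigma$ is a sheet for every $t\in\R$.

It follows that $w+\R e\subset D$ for every $w\in\Sigma-\Sigma$ with $\ell(w)\ne0$. Let $y'\in\Sigma$. By hypothesis, $y$ is a limit of points $z\in\Sigma$ with $\ell(z)\ne\ell(y')$. As $D$ is closed, $y+te-y'\in D$ for all $t$. Item 2 of Lemma~\ref{l.D} gives $y+te\in\Sigma$.
\end{proof}

We also need to take limits of sheets. Let $P$ be an integral manifold of $E$, not necessarily complete, and let $y\in P$. Because $f$ expands $E$, the intrinsic ball of any given radius around $f^n(y)$ in $f^n(P)$ is relatively compact for large $n$, and it comes from a neighborhood of $y$ which shrinks as $n$ grows. These balls are covered by graphs of uniform size with equicontinuous tangent planes. By the Arzel\`a--Ascoli theorem, after integer translations, a subsequence of these pointed manifolds converges to a complete integral manifold. So a sheet exists as soon as $E$ has an integral manifold.

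If $P$ is itself a sheet $\Sigma$, we first translate it so that $y=0$. The limit is then a sheet $\Sigma'$, which we call a \emph{blow-up} of $\Sigma$ at $y$. Each of its points is a limit of points $L^ny_n$ with $y_n\in\Sigma$ and $y_n\to0$. Hence, if a neighborhood of $0$ in $\Sigma$ lies in an invariant subspace, so does $\Sigma'$. If $\Sigma+V_1=\Sigma$ for an invariant subspace $V_1$, then $\Sigma'+V_1-\Sigma'\subset D$, and so $\Sigma'+V_1=\Sigma'$ by Lemma~\ref{l.D}.

\begin{proof}[Proof of Proposition~\ref{p.linear}]
We use repeatedly that an irreducible invariant subquotient of $V$ has dimension $1$ or $2$, and that $L$ acts on it as a similarity for a suitable norm.

\smallskip\noindent\emph{Step 1: some invariant subspace is a sheet.}
Call a pair $V_1\subset V_2$ of invariant subspaces \emph{admissible} if there is a sheet $\Sigma$ with $\Sigma+V_1=\Sigma\subset V_2$. The pair $(0,V)$ is admissible. Choose an admissible pair with $\dim V_2/V_1$ as small as possible, and suppose that $V_1\ne V_2$. Let $F/V_1$ be an irreducible invariant subspace of $V_2/V_1$ whose eigenvalues have the least modulus occurring in $V_2/V_1$.

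Suppose first that $F\ne V_2$. Choose an invariant subspace $V_3$ with $F\subset V_3\subset V_2$ and $V_2/V_3$ irreducible. No non-empty open subset of $\Sigma$ lies in a translate of $V_3$, since a blow-up would then show that $(V_1,V_3)$ is admissible. So at each $y\in\Sigma$ some linear form $\ell$ vanishing on $V_3$ fails to be locally constant. By the choice of $F$, Lemma~\ref{l.shear} applies to this $\ell$ and to every $e\in F$. Thus $\Sigma+F=\Sigma$, and $(F,V_2)$ is admissible. This contradicts minimality.

Suppose next that $F=V_2$. By minimality $\Sigma$ is not a translate of $V_1$, so its projection to $V_2/V_1$ fails to be locally constant at some point $y$.
\begin{itemize}
\item If $V_2/V_1$ is a line, then $\Sigma$ is the preimage of a non-degenerate closed interval. As $\Sigma$ has no boundary, $\Sigma=V_2$.
\item If $V_2/V_1$ is a plane, then up to scale at most one non-zero linear form on this plane is locally constant on $\Sigma$ at $y$. By Lemma~\ref{l.shear}, the projection of $\Sigma$ contains every line through the projection of $y$, with at most one exception. As $\Sigma$ is closed, $\Sigma=V_2$.
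\end{itemize}
In both cases $(V_2,V_2)$ is admissible, again a contradiction.

Hence $V_1=V_2$ is a sheet. We call it $V^c$.

\smallskip\noindent\emph{Step 2: the spectral gap.}
Let $\mu$ be the largest modulus of an eigenvalue on $V^c$, and suppose that $V/V^c$ has an eigenvalue of modulus $\nu\le\mu$. Choose invariant subspaces $V_1\subset V^c\subset V_2$ such that $V^c/V_1$ and $V_2/V^c$ are irreducible, of moduli $\mu$ and $\nu$.

Suppose that $V^c/V_1$ has an invariant complement $F/V_1$ in $V_2/V_1$. Take $e\in F\setminus V_1$ and a non-zero form $\ell$ on $V_2$ vanishing on $F$. The products in Lemma~\ref{l.shear} are of order $(\nu/\mu)^n$. The lemma, applied to the sheet $V^c$, gives $e\in V^c$, which is false.

Otherwise $L$ acts on $V_2/V_1$ as a real or complex Jordan block of length two, with $V^c/V_1$ as its eigenspace. Choose a complement $F/V_1$ which is invariant under the semisimple part of $L$. Then $\dim F=k$, and $L^nF\to V^c$ as $n\to+\infty$. Since $V^c\subset D$, Lemma~\ref{l.D} shows that $F$ is a sheet. Take $e\in V^c\setminus V_1$ and a non-zero form $\ell$ on $V_2$ vanishing on $V^c$. Since $\mu=\nu$, Lemma~\ref{l.shear} applies to the sheet $F$ and gives $e\in F$, which is false.

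\smallskip\noindent\emph{Step 3: uniqueness.}
By Step 2, Lemma~\ref{l.shear} applies with $V_1=0$ and $V_2=V$ to every $e\in V^c$ and every form $\ell$ vanishing on $V^c$. Let $\Sigma$ be a sheet, and suppose that such an $\ell$ is not locally constant at some $y\in\Sigma$. Then $y+V^c\subset\Sigma$. This subset is closed in $\Sigma$, and it is open by invariance of domain, so it is all of $\Sigma$. But then $\ell$ is constant on $\Sigma$, a contradiction. Hence $\Sigma$ is contained in a translate of $V^c$, and therefore equal to it.
\end{proof}

\section{The construction for Theorem~\ref{t.example}}

In this section $\T=\R/2\pi\Z$. On $\T^3$, with coordinates $(x,y,t)$ and $\zeta=x+iy$, consider the contact form
\[
\alpha=\cos t\,dx+\sin t\,dy=\re(e^{-it}d\zeta).
\]
Along its unstable leaves, our diffeomorphism acts in three steps. The first squeezes a wide cone of vectors transverse to $\ker\alpha$ into a thin cone, whose direction depends wildly on the point. The second is a large dilation, after which this direction varies slowly. The third returns each thin cone to a wide one. We construct the third step first, since it fixes the sizes of the cones.

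\begin{lem}\label{l.return}
There are smooth functions $a\colon\T^4\to\R$ and $b_e\colon\T^4\to\C$, the latter depending smoothly on a unit vector $e\in\R^4$, with the following property. The diffeomorphism
\[
\Phi_e(\zeta,t,z)=\bigl(\zeta+e^{it}b_e(z),\ t+a(z),\ z\bigr)
\]
of $\T^3\times\T^4$ sends the constant vector field $(0,0,e)$ to a vector field on which $\alpha$ is everywhere positive.
\end{lem}

\begin{proof}
Let $a(z)=\sum_{j=1}^42^{-j}\sin z_j$. This function is not constant on any line $z+\R e$. Indeed, if $j$ is the first index with $e_j\ne0$, the terms of frequency $|e_j|$ cannot cancel, because $2^{-j}>\sum_{j<i\le4}2^{-i}$. Being analytic, $a$ is not constant on any segment.

Let a prime denote the derivative in the direction $e$, and put
\[
\psi(z)=\int_0^1(1-s)\,a'(z+se)^2\,ds,\qquad b_e=(\psi-ia')\,e^{ia}.
\]
The value of $\alpha$ on the image of $(0,0,e)$ is
\[
\re(e^{-ia}b_e')=\psi'+(a')^2=\int_0^1a'(z+se)^2\,ds>0,
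\]
where the second equality is an integration by parts.
\end{proof}

The first step is a Nash twist.

\begin{lem}\label{l.squeeze}
For every $\tau>0$ there are a number $K>0$ and smooth maps $g\colon\T^3\to\R^4$ and $e\colon\T^3\to\R^4$, with $|e|=1$, such that $K\tau\ge2$ and
\[
|Dg(v)-K\alpha(v)\,e(p)|\le\tfrac12K\tau|v|\qquad\text{for all }p\in\T^3\text{ and }v\in T_p\T^3 .
\]
\end{lem}

\begin{proof}
Let $R$ be a large integer, and put $t_j=\pi j/R$ for $j\in\Z/2R\Z$. Choose smooth functions $\chi_j(t)$ with $\sum\chi_j^2=1$, where $\chi_j$ has support in the open interval of radius $\pi/R$ around $t_j$. Choose $k_j\in\Z^2$ within distance $1$ of $K(\cos t_j,\sin t_j)$. Identify $\R^4$ with $\C^2$ and set
\[
g=\Bigl(\ \sum_{j\text{ even}}\chi_j(t)\,e^{ik_j\cdot(x,y)},\ \ \sum_{j\text{ odd}}\chi_j(t)\,e^{ik_j\cdot(x,y)}\Bigr).
\]
The terms within each sum have disjoint supports, so $|g|=1$. On the support of $\chi_j$ we have $k_j\cdot(dx,dy)=K\alpha+O(K/R+1)$. Hence
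\[
Dg=K\alpha\cdot ig+O\bigl(K/R+1+\max_j\|\chi_j'\|_\infty\bigr).
\]
Let $e(p)=ig(p)$, and take first $R$ and then $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.example}]
Let $M=(\T^2)^{10}$, and let $A$ act on each factor by the matrix $\bigl(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\bigr)$, with unstable eigenvalue $\lambda$. Denote the first coordinates of the ten factors by
\[
(p,q,z)\in\T^3\times\T^3\times\T^4 .
\]
These coordinates identify the unstable bundle $V$ of $A$ with $\R^{10}$. We write $\alpha_p$ and $\alpha_q$ for the form $\alpha$ in the variables $p$ and $q$. For $e\in\R^4$, let $\hat e\in V$ be the vector with $z$-component $e$ and no other component. Let $J$ be the automorphism of $M$ which exchanges the three $p$-factors with the three $q$-factors.

By a \emph{slide} we mean a map which translates some of the factors along their unstable directions, by amounts that are smooth real functions of the remaining factors. A slide is a volume preserving diffeomorphism, isotopic to the identity. It preserves $V$ and induces the identity on $TM/V$. We specify slides by their effect on the first coordinates.

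Regard $\Phi_e$ as acting on $(q,z)$ and fixing $p$. By Lemma~\ref{l.return} and compactness, there are $\theta,\eta\in(0,1)$ such that, at every point and for every unit vector $e$,
\begin{equation}\label{e.return}
|v-\hat e|\le\eta\ \text{ and }\ |v'-D\Phi_e(v)|\le\eta
\quad\Longrightarrow\quad\alpha_q(v')>\theta|v'| .
\end{equation}
Take $\tau<\theta\eta$, and let $K$, $g$ and $e(\cdot)$ be given by Lemma~\ref{l.squeeze}. Let $S$ be the slide $z\mapsto z+g(p)$. For $v\in V$ we have
\begin{equation}\label{e.squeeze}
|DS(v)-K\alpha_p(v)\,\hat e(p)|\le K\tau|v| .
\end{equation}

Let $m$ be a large integer. For $\xi\in M$, let $p^-(\xi)$ be the $p$-coordinate of $A^{-m}\xi$; it depends only on the $p$-factors of $\xi$. Define $\Phi\colon M\to M$ by the formula for $\Phi_e$, with $e=e(p^-(\xi))$. This map is a composition of two slides. The first moves the $\zeta$-part of $q$, and the second moves its $t$-part. The derivative of $p^-$ along $V$ has norm $\lambda^{-m}$, so $D\Phi|_V=D\Phi_e+O(\lambda^{-m})$. We set
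\[
f=J\circ\Phi\circ A^m\circ S .
\]

This is a smooth volume preserving diffeomorphism. Its linear part is $JA^m$, whose unstable eigenvalues are $\pm\lambda^m$. Since $S$ does not move the $p$-factors, at a point with first coordinates $(p,q,z)$ we have
\begin{equation}\label{e.Df}
Df|_V=\lambda^m\,J\,\bigl(D\Phi_{e(p)}+O(\lambda^{-m})\bigr)\,DS .
\end{equation}
The maps $S$ and $\Phi_e$ do not depend on $m$. So for large $m$ the invariant bundle $V$ is uniformly expanded, while $TM/V$ is contracted by the factor $\lambda^{-m}$. Hence $f$ is Anosov, with $E^u=V$.

Consider the cone field
\[
\mathcal C=\{v\in V:\ |\alpha_p(v)|\ge\theta|v|\}.
\]
Let $v\in V$ be a non-zero vector with $|\alpha_p(v)|\ge(\tau/\eta)|v|$. By the choice of $\tau$, this includes every non-zero vector of $\mathcal C$. By (\ref{e.squeeze}), the vector $DS(v)/(K\alpha_p(v))$ is within $\eta$ of $\hat e(p)$. For large $m$, it then follows from (\ref{e.return}) and (\ref{e.Df}) that $Df(v)$ lies in the interior of $\mathcal C$.

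The cone criterion \cite[Appendix B]{BDV} now gives a dominated splitting $V=E^c\oplus E^{uu}$, where $E^{uu}$ is a line field inside $\mathcal C$ and $E^c$ avoids the interior of $\mathcal C$. So $f$ is partially hyperbolic, with bundles of dimensions $10$, $9$ and $1$.

To compare the rates, note that by what we have just shown, a vector $v\in E^c$ must satisfy $|\alpha_p(v)|\le(\tau/\eta)|v|$. Therefore (\ref{e.squeeze}) gives
\[
|DS(v)|\le K\tau(1+1/\eta)|v|\ \text{ on }E^c,\qquad
|DS(v)|\ge K(\theta-\tau)|v|\ \text{ on }E^{uu}.
\]
The norms of $D\Phi_e$ and of its inverse are bounded independently of $\tau$. So if $\tau$ is chosen small, and then $m$ large, (\ref{e.Df}) shows that the partial hyperbolicity is absolute.

Every diffeomorphism $C^1$ close to $f$ is Anosov and partially hyperbolic, with the same dimensions and the same linear part $JA^m$. This linear map has no dominated splitting of its unstable space. By Theorem~\ref{t.torus}, the center bundle of such a diffeomorphism has no integral manifold.
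\end{proof}

\begin{thebibliography}{BGHP}

\bibitem[BDV]{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem[BF]{BF} C. Bonatti and J. Franks, A H\"older continuous vector field tangent to many foliations, in \emph{Modern dynamical systems and applications}, Cambridge Univ. Press, 2004.

\bibitem[BGHP]{BGHP} C. Bonatti, A. Gogolev, A. Hammerlindl and R. Potrie, Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence, \emph{Geom. Topol.} 24 (2020).

\bibitem[Br]{Br} M. Brin, On dynamical coherence, \emph{Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem[BBI]{BBI} M. Brin, D. Burago and S. Ivanov, Dynamical coherence of partially hyperbolic diffeomorphisms of the 3-torus, \emph{J. Mod. Dyn.} 3 (2009).

\bibitem[BW]{BW} K. Burns and A. Wilkinson, Dynamical coherence and center bunching, \emph{Discrete Contin. Dyn. Syst.} 22 (2008).

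\bibitem[FPS]{FPS} T. Fisher, R. Potrie and M. Sambarino, Dynamical coherence of partially hyperbolic diffeomorphisms of tori isotopic to Anosov, \emph{Math. Z.} 278 (2014).

\bibitem[Fr]{Fr} J. Franks, Anosov diffeomorphisms, in \emph{Global Analysis}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

\bibitem[Go]{Go} A. Gogolev, Smooth conjugacy of Anosov diffeomorphisms on higher-dimensional tori, \emph{J. Mod. Dyn.} 2 (2008).

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Ha]{Ha} A. Hammerlindl, Leaf conjugacies on the torus, \emph{Ergodic Theory Dynam. Systems} 33 (2013).

\bibitem[HP]{HP} A. Hammerlindl and R. Potrie, Pointwise partial hyperbolicity in three-dimensional nilmanifolds, \emph{J. London Math. Soc.} 89 (2014).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

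\bibitem[Hu]{Hu} T. Humbert, Unstable entropy for Anosov diffeomorphisms on tori isotopic to Anosov linear maps, arXiv:2610.24647.

\bibitem[JPL]{JPL} M. Jiang, Ya. Pesin and R. de la Llave, On the integrability of intermediate distributions for Anosov diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 15 (1995).

\bibitem[Ma]{Ma} A. Manning, There are no new Anosov diffeomorphisms on tori, \emph{Amer. J. Math.} 96 (1974).

\bibitem[Na]{Na} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).

\bibitem[PS]{PS} L. P. Pi\~neyr\'ua and M. Sambarino, Dynamical coherence in isotopy classes of fibered lifted partially hyperbolic diffeomorphisms, arXiv:2302.01951.

\bibitem[Po]{Po} R. Potrie, Partial hyperbolicity and foliations in $\T^3$, \emph{J. Mod. Dyn.} 9 (2015).

\bibitem[RHU]{RHU} F. Rodriguez Hertz, J. Rodriguez Hertz and R. Ures, A non-dynamically coherent example on $\T^3$, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016).

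\bibitem[Wi]{Wi} A. Wilkinson, Stable ergodicity of the time-one map of a geodesic flow, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\end{thebibliography}

\end{document}
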